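\documentclass[notitlepage,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\begin{document}

\title{Emergence of solitary waves in chains of beads with steep contact forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an infinite chain of touching beads with a power-law contact force.
When the exponent is large enough, every disturbance of finite energy that
enters a region at rest develops a leading solitary wave. No condition is
imposed on its size or shape. Moreover, equilibria and solitary waves are the
only motions that stay exponentially localized for all time. Both results come
from a comparison principle: pushes from behind can never slow the front down.
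\end{abstract}

A chain of beads is a row of equal elastic bodies that repel each other when
compressed and do not interact otherwise. It describes Newton's cradle on the
time scale of an impact, when the strings play no role. The displacements of
the beads satisfy
\begin{equation}
\ddot q_j=F(q_{j-1}-q_j)-F(q_j-q_{j+1}),\qquad F(r)=r_+^{\,p},\quad p>1.
\label{Eq}
\end{equation}
Spheres correspond to $p=3/2$. With $r_j=q_{j-1}-q_j$, $v_j=\dot q_j$ and
$W(r)=r_+^{p+1}/(p+1)$, the energy is $H=\sum_j(v_j^2/2+W(r_j))$.

The linearized force vanishes at rest. For this reason the bifurcation methods
that Garc\'ia-Azpeitia \cite{GA} applies to pendula and to Newton's cradle do
not reach the beads. Nor is there a regime of small amplitude, because
(\ref{Eq}) is invariant under
\[
q(t)\mapsto\ell\,q(ct),\qquad\ell=\ell(c)=c^{2/(p-1)}.
\]

Nesterenko \cite{Ne} discovered that the chain carries solitary waves
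$q_j=\ell Q(ct-j)$. Their existence is proven in \cite{FW,Ma,He,SK}, and their
doubly exponential decay in \cite{EP}. Their importance comes from the
observation that they form by themselves after an impact \cite{LN,HS,CPKD}. We
prove this observation for all exponents above an absolute constant $p_0$.

\emph{Theorem \ref{T1}.} Let $p\ge p_0$. Take any solution of finite energy
whose beads $j\ge0$ are initially at rest and touching. If these beads are ever
set in motion, then the leading part of the solution converges, as
$t\to\infty$, to a solitary wave of positive speed.

\emph{Theorem \ref{T2}.} Let $p\ge p_0$. A solution that is exponentially
localized around some moving center, uniformly for $t\in\mathbb R$, is an
equilibrium or one of the waves $\ell Q(ct-j)$, up to symmetries.

Thus the chain has no exponentially localized traveling breathers, bound states
of several pulses, or solitary waves of another shape. When a single bead
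strikes the chain, the wave takes all but a fraction $(3/4)^p$ of the energy
(Section 3.1).

For the Toda lattice, large data can be treated by inverse scattering
\cite{KT}. For nonintegrable chains, the results on convergence to a solitary
wave that we know are local. Friesecke and Pego \cite{FP} and Mizumachi
\cite{Mi} treat perturbations of small waves. Closest to our setting, Herrmann
and Matthies \cite{HM} prove local uniqueness and stability of waves near the
hard-sphere limit, for singular potentials; see also \cite{He2}. James,
Kevrekidis and Cuevas \cite{JKC} exclude time-periodic standing breathers for
(\ref{Eq}).

We also work near the hard-sphere limit, where the wave is close to a sequence
of binary collisions \cite{RL}. However, $p$ is fixed independently of the
data. The solution may contain any number of pulses and of multiple collisions,
and it need not be close to any known motion.

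The main step is a comparison principle. We use the transmitted impulse as the
independent variable, and show that a pulse which is steeper than the solitary
wave at one contact is again steeper at the next. This gives a quantity that is
monotone along the chain. Ordering fronts by steepness is an idea from
parabolic equations \cite{KPP}. Deducing convergence from the rigidity of limit
solutions follows Martel and Merle \cite{MM}.

The results have two limitations. First, $p_0$ is large and is not computed, so
touching spheres are not covered. For $p=3/2$ we prove the analogue of Theorem
\ref{T1} only for beads separated by gaps, below an explicit energy (Section
3.3). Second, for general data we identify only the leading wave.

Section 1 introduces the variables and the estimates on the wave. Section 2
proves the comparison principle and the two theorems. Section 3 contains the
applications. The shape of the wave for large $p$ is derived in the appendix.

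\section{Setting up the problem}

Unless stated otherwise, $p$ is large, $C$ is an absolute constant, and $o(1)$
refers to $p\to\infty$, uniformly in the solution. We write $A\lesssim B$ for
$A\le e^{o(p)}B$, and $A\approx B$ if also $B\lesssim A$. Powers of $p$ are
absorbed by this notation. If $A\lesssim a^pB$ and $a<b$, then $A\le b^pB$ for
large $p$.

\subsection{Fronts}

For data of finite energy, $q-q(0)$ solves a locally Lipschitz equation in the
space of square summable sequences. The energy is conserved and the solution is
global.

Suppose that $q_j(0)=v_j(0)=0$ for $j\ge0$. By Gronwall's inequality, $q_j$ and
$v_j$ decay faster than any exponential as $j\to+\infty$, on bounded time
intervals. Set $X_j=\sum_{i\ge j}q_i$ and $P_j=\dot X_j$. Then
\begin{equation}
\dot X_j=P_j,\qquad\dot P_j=F(r_j),\qquad r_j=X_{j-1}-2X_j+X_{j+1}.
\label{X}
\end{equation}
So $P_j$ is the impulse that has crossed the contact $j$. It is nondecreasing,
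because $F\ge0$. We denote by $Z$ the sequence of pairs $(X_j,P_j)$, and put
\[
\|Z\|_k=\sup_{j\ge k}\,2^{p(j-k)}\left(|X_j|+|P_j|\right).
\]

\begin{definition}
A front is a family $(X_j)_{j\ge0}$ of convex nondecreasing $C^1$ functions on
an interval $(t_-,\infty)$, $t_-\ge-\infty$, that tend to zero at $t_-$,
satisfy (\ref{X}) for $j\ge1$, and have $\|Z\|_1$ locally bounded.
\end{definition}

No equation is imposed on $X_0$, which represents everything that happens
behind. Shifts of a front are fronts, and so are the rescalings
\[
X^c_j(t)=\ell^{-1}X_j(t/c).
\]

\subsection{The solitary wave}

Let $K(t)=(1-|t|)_+$. The only result that we quote is the following existence
theorem \cite{SK,He}: there is a continuous even function $R\ge0$, not
identically zero, nonincreasing on $[0,\infty)$ and tending to zero, such that
\begin{equation}
R=K*R^p. \label{R}
\end{equation}
Equation (\ref{R}) forces $R>0$. Define
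\[
\bar F=R^p,\quad\bar P(t)=\int_{-\infty}^t\bar F,\quad
\bar X(t)=\int_{-\infty}^t\bar P,\quad I=\bar P(\infty).
\]
Then $\bar X_j(t)=\bar X(t-j)$ solves (\ref{X}), with $\bar r_j(t)=R(t-j)$.
This is the wave of speed one, and $Q(t)=\bar X(t)-\bar X(t-1)$. The next
proposition is proven in the appendix.

\begin{proposition}
\label{wave}For large $p$:
\begin{enumerate}
\item[(i)] $R^{p-1}\le p+1$, and $R(t+1)\le R(t)^p$ for $t\ge0$.
\item[(ii)] As $p\to\infty$, we have $I\to1$, $R\to K$ uniformly,
$\bar X\to t_+$ locally uniformly, and $\bar P(t)\to1$ for $t>0$.
\item[(iii)] $\min(\bar P,I-\bar P)\le3\bar F$.
\item[(iv)] $\|\bar Z(t)\|_1+\|\dot{\bar Z}(t)\|_1\lesssim4^{-p}\bar P(t)$ for
$t\le1/4$.
\end{enumerate}
\end{proposition}

We observe each contact a quarter of a time unit after its peak. Set
\[
x_*=\bar X(1/4),\qquad z_0=\bar P(-3/4),\qquad z_1=\bar P(1/4),
\]
and define the increasing function $\sigma$ by $\bar P=\sigma(\bar X)$. Since
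$\sigma'(\bar X)=\bar F/\bar P$, it is concave on $[x_*,\infty)$. By (ii) and
(iii),
\begin{equation}
x_*=\tfrac14+o(1),\qquad
I-z_1\approx\sigma'(x_*)\approx\bar F(t)\approx0.75^p
\quad\text{for }|t-\tfrac14|\le\tfrac1p. \label{size}
\end{equation}

\subsection{The beads ahead of the pulse}

Write the equations (\ref{X}) with $j\ge k$ as $\dot Z=G(X_{k-1},Z)$.

\begin{proposition}
\label{light}Fix $b\in[1/4,1)$. If $0\le x,x'\le b+o(1)$ and
$\|Z\|_k,\|Z'\|_k=o(1)$, then
\[
\|G(x,Z)-G(x',Z')\|_k\le2\|Z-Z'\|_k+e^{o(p)}b^p|x-x'|.
\]
If $\|Z\|_k\lesssim4^{-p}$ at some time, then
$\|Z\|_k+\|\dot Z\|_k\lesssim b^p$ during the next unit of time, as long as
$X_{k-1}\le b+o(1)$.
\end{proposition}

\begin{proof}
We have $r_k\le b+o(1)$, so $F'(r_k)\lesssim b^p$. For $j>k$ we have
$r_j=o(1)$, so $F'(r_j)\le8^{-p}$. This compensates the ratio $2^p$ of
consecutive weights and gives the first claim. The second follows from
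$G(0,0)=0$ and Gronwall's inequality.
\end{proof}

\section{Main results: comparison and convergence}

\subsection{The comparison principle}

Fix
\[
\alpha=0.27^p,\qquad\beta=0.7^p.
\]

\begin{definition}
\label{dom}We say that $X_k$ dominates the wave of speed one, with margin
$\mu\in(0,1]$, if there is a time $T$ with $X_k(T)=x_*$ such that
\begin{align}
\|Z(T)-\bar Z(k+\tfrac14)\|_{k+1}&\le\alpha\mu,\label{D1}\\
P_k(t)&\ge\sigma(X_k(t))+\beta\mu\quad\text{for all }t\ge T.\label{D2}
\end{align}
We say that $X_k$ dominates the wave of speed $c$ if this holds for $X^c$.
\end{definition}

Condition (\ref{D2}) is one-sided, so it allows arbitrarily strong pushes at
arbitrary later times. Every sufficiently abrupt signal dominates.

\begin{proposition}
\label{start}If $X_k(t_0)\le1/8$, $\|Z(t_0)\|_{k+1}\le4^{-p}$ and
$X_k(t_0+\frac1{20})\ge x_*$, then $X_k$ dominates the wave of speed one with
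margin $1$.
\end{proposition}

\begin{proof}
Convexity gives $P_k\ge2$ after $T$, hence (\ref{D2}). Both states in
(\ref{D1}) have norm $\lesssim4^{-p}$, by Propositions \ref{wave} and
\ref{light}.
\end{proof}

While $r_1>0$, we can use $z=P_1$ as the independent variable. Put $e=W(r_1)$
and $h=dt/dz=1/F(r_1)$. Then
\begin{equation}
\frac{de}{dz}=P_0-2z+P_2,\qquad\frac{dX_1}{dz}=zh,\qquad
\frac{dZ}{dz}=h\,G(X_1,Z), \label{z}
\end{equation}
where the last equation concerns $j\ge2$. Let $\bar h(z)$ be the function $h$
of the wave.

\begin{proposition}
\label{comp}There is $p_0$ such that the following holds for $p\ge p_0$, with a
constant $\vartheta=\vartheta(p)>0$. Suppose that $X_0$ dominates the wave of
speed one with margin $\mu$, and let $\zeta=P_1(T)$. Then $r_1$ stays positive
from time $T$ until $P_1$ reaches $z_1$. The number
\[
\xi=\int_\zeta^{z_1}z\,|h-\bar h|\,dz
\]
satisfies $0.9^p\mu\le\xi\le1$, and $X_1$ dominates the wave of speed
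$1+\vartheta\xi$.
\end{proposition}

\begin{proof}
In Steps 1 and 2, a bar denotes the value on the wave at the moment when
$\bar P_1=z$, and $\delta f=f-\bar f$.

\medskip\noindent\emph{Step 1: the collision is steeper than that of the wave.}
By (\ref{D1}), $|\zeta-z_0|\le\alpha\mu$ and $r_1(T)=1/4+o(1)$. Hence
$e(\zeta)\approx4^{-p}$ and $\zeta>0$. For $z\le1/4$, Proposition \ref{wave}
shows that $d\bar e/dz$ and $d\bar X_1/dz$ are bounded by $C$, and that
$\|d\bar Z/dz\|_2\lesssim4^{-p}$. Therefore
\begin{equation}
|\delta e(\zeta)|+|\delta X_1(\zeta)|\le C\alpha\mu,\qquad
\|\delta Z(\zeta)\|_2\le C2^{-p}\alpha\mu. \label{init}
\end{equation}
We work on the largest interval starting at $\zeta$, and contained in
$[\zeta,z_1]$, on which
\begin{equation}
e\ge\bar e-p\alpha,\qquad X_1\le x_*+1/p,\qquad\|Z\|_2\le1/p. \label{boot}
\end{equation}

For $z\le1/4$ we have $\dot r_1\ge z_1-1/2\ge1/3$. So $e\ge e(\zeta)$, and
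(\ref{boot}) gives $\bar e\lesssim1.08^pe$. On $[z_0,z_1]$ we have
$\bar r_1\ge1/5$, so $\bar e\gtrsim\min(z,I-z)$ by (iii). For $z\ge1/4$ this
gives $\bar e\gtrsim0.75^p$, and hence $e\ge\bar e/2$. Moreover,
\[
\int_{z_0}^{z_1}\bar h\,dz=1,\qquad
\int_0^{z_0}z\bar h\,dz=\bar X(-3/4)\lesssim4^{-p}.
\]
Integrating over our interval, we obtain
\begin{equation}
\int\frac{z(I-z)\bar h}{e}\,dz\lesssim1.08^p,\qquad
\int\frac{z\bar h}{e}\,dz\lesssim0.75^{-p},\qquad\int h\,dz\le C.
\label{int}
\end{equation}
For the last bound, note that $h\le2\bar h$ when $z\ge1/4$. When $z\le1/4$, the
time spent with $r_1\le1$ is at most $3$, and $h\le1$ otherwise.

Since $h/\bar h=(\bar e/e)^{p/(p+1)}$, we have
\begin{equation}
|h-\bar h|\le\bar h\,|\delta e|/e. \label{h}
\end{equation}
Let $\xi(z)=\int_\zeta^zs|h-\bar h|\,ds$ and
$D(z)=\sup_{[\zeta,z]}|\delta e|$. By (\ref{z}),
\[
\frac{d\,\delta Z}{dz}=h\,[G(X_1,Z)-G(\bar X_1,\bar Z)]
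+(h-\bar h)\,G(\bar X_1,\bar Z),
\]
and $\|G(\bar X_1,\bar Z)\|_2\lesssim4^{-p}z$ by (iv). Thus (\ref{init}),
Proposition \ref{light} and Gronwall's inequality yield
\begin{equation}
|\delta X_1|\le\xi(z)+C\alpha\mu,\qquad
\|\delta Z\|_2\lesssim2^{-p}\alpha\mu+4^{-p}\xi(z). \label{dZ}
\end{equation}
By Fubini's theorem, (\ref{int}) and (\ref{h}),
\begin{equation}
\int_\zeta^z\xi(s)\,ds\le\int_\zeta^zs(I-s)|h-\bar h|\,ds\lesssim1.08^pD(z).
\label{fub}
\end{equation}

We split $\delta P_0=u-w$ into a favorable part and an error:
\[
u=P_0-\sigma(\min(X_0,\bar X_0))\ge\beta\mu,\qquad
0\le w\le\sigma'(x_*)(\bar X_0-X_0)_+.
\]
Here we used (\ref{D2}) and $X_0\ge x_*$. Since $X_0=r_1+2X_1-X_2$ and $r_1$ is
a concave function of $e$,
\[
(\bar X_0-X_0)_+\le h|\delta e|+2|\delta X_1|+|\delta X_2|.
\]
Let $A(z)=\int_\zeta^zu$, which is increasing. We integrate
$d\,\delta e/dz=u-w+\delta P_2$ using (\ref{size}), (\ref{int}), (\ref{dZ}) and
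(\ref{fub}). Because $0.75\cdot1.08<1$, the result is
\[
|\delta e-A|\le C\alpha\mu+D/4.
\]
Consequently $D\le\frac43A+C\alpha\mu$ and
$\delta e\ge\frac23A-C\alpha\mu$. For $z\ge1/4$ we have $A\ge\beta\mu/5$. Hence
\begin{equation}
\delta e\ge-C\alpha\mu\ \text{ always},\qquad
\delta e\ge\max(\beta\mu/10,\,D/4)\ \text{ for }z\ge1/4. \label{steep}
\end{equation}

In particular, $h>\bar h$ is possible only for $z<1/4$. By (\ref{int}) and
(\ref{h}), $\int z(h-\bar h)_+\,dz\lesssim1.08^p\alpha\mu$. Since
$1.08\cdot0.27<0.3$, this gives
\begin{equation}
|\delta X_1+\xi(z)|\le0.3^p\mu. \label{sign}
\end{equation}
As $X_1\ge0$ and $\bar X_1\le x_*$, it follows that $\xi(z)\le1/3$. Now
(\ref{dZ}), (\ref{steep}), (\ref{sign}) and (iv) make the three inequalities in
(\ref{boot}) strict. Therefore the interval is all of $[\zeta,z_1]$, and $P_1$
reaches $z_1$ at a finite time $t_1$.

\medskip\noindent\emph{Step 2: the state after the collision.}
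Consider the values of $z$ that the wave crosses in the last $1/p$ units of
time before reaching $z_1$. There $\bar e\approx0.75^p$, so (\ref{steep}) gives
$\bar h-h\gtrsim\bar h\beta\mu/\bar e$. Hence
$\xi\gtrsim(0.7/0.75)^p\mu$, and $\xi\ge0.9^p\mu$. By (\ref{dZ}) and
(\ref{sign}), at $z=z_1$,
\begin{equation}
-2\xi\le\delta X_1\le-\xi/2,\qquad\|\delta Z\|_2\lesssim4^{-p}\xi.
\label{end}
\end{equation}

Let $\rho_0=\delta r_1(z_1)>0$. We claim that
\begin{equation}
\rho_0\gtrsim\xi. \label{rho}
\end{equation}
This is clear if $\rho_0\ge1/p$. Otherwise
$\delta e(z_1)\lesssim0.75^p\rho_0$, while (\ref{int}), (\ref{h}) and
(\ref{steep}) give $\xi\lesssim0.75^{-p}\delta e(z_1)$.

By (\ref{end}), $X_1$ reaches $x_*$ at a time $T'\in(t_1,t_1+3\xi]$. Until then
$\|\dot Z\|_2\lesssim4^{-p}$, by Proposition \ref{light}. So
$\|Z(T')-\bar Z(\frac54)\|_2\lesssim4^{-p}\xi$, and
\begin{equation}
\|Z(T')-\bar Z(\tfrac54)\|_2\le\alpha\xi/2. \label{G1}
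\end{equation}

\medskip\noindent\emph{Step 3: the gain is never lost.} We prove that
\begin{equation}
P_1\ge\sigma(X_1)+2\beta\xi\quad\text{for }t\ge T'. \label{G2}
\end{equation}
Since $\sigma<I$ and $P_1$ is nondecreasing, it suffices to work on the
interval of times $t=t_1+s$, $s\ge0$, on which $P_1\le I+2\beta$. Bars now
denote the wave at time $5/4+s$. Put
\[
y=\delta P_1,\quad M(s)=\sup_{[0,s]}|y|,\quad\rho=\delta r_1,\quad
a(s)=F'(R(\tfrac14+s)).
\]
Then $y(0)=0$, $M=o(1)$ and $|\delta X_1|\le2\xi+sM$. The convexity of $F$
gives
\begin{equation}
\dot y\ge a\rho,\qquad
\rho(s)=\rho_0+\big[\delta X_0+\delta X_2\big]_0^s-2\int_0^sy. \label{y}
\end{equation}

We first bound $\delta X_0$ from below. By (\ref{end}),
$\delta X_0(0)\ge-5\xi$. By (\ref{D2}), the derivative of $\delta X_0$ is at
least $-\sigma'(X_0)(\delta X_0)_-$. Since $P_0\ge1/2$, we have
$\int\sigma'(X_0)\,ds\le2(I-z_1)$. Gronwall's inequality gives
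$[\delta X_0]_0^s\ge-0.8^p\xi$.

Next we bound $\delta X_2$. Let $\varepsilon=10^{-4}$ and
$s_*=3/4-\varepsilon$. For $s\le s_*$, both $X_1$ and $\bar X_1$ are at most
$1-\varepsilon+o(1)$. So Proposition \ref{light} and (\ref{end}) give
$|\delta X_2|\lesssim(1-\varepsilon)^p(\xi+M)$.

For later times a rough bound is enough. The energy
$\sum_{j\ge1}(v_j^2/2+W(r_{j+1}))$ equals $1/2+o(1)$ at $s=0$, and its
derivative is $F(r_1)v_1\le P_1\dot P_1$. Thus it stays below $1$, and
$F'(r_j)\le p(p+1)$ for $j\ge2$. The wave obeys the same bound, by (i). Hence
$|\delta\ddot X_j|\le9p^2\sup_{i\ge1}|\delta X_i|$ for $j\ge2$, and
\[
|\delta X_2|\le C(1+s)e^{3ps}(\xi+M).
\]

With (\ref{rho}), these bounds show that
$\rho\ge\frac12\rho_0\mathbf 1_{s\le s_*}-\omega$, where
\[
\omega=3M\ \text{ for }s\le s_*,\qquad
\omega=C(1+s)e^{3ps}(\xi+M)\ \text{ for }s>s_*.
\]
We have $\int_0^{s_*}a\lesssim0.75^p$. By (i) and (ii),
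$R(\frac14+s)\le(2\varepsilon)^{p^n}$ for $s\ge s_*+n$ and $n=0,1,\dots$. Since
$2\varepsilon e^6<0.1$, it follows that
\[
B(s):=\int_0^sa\,\omega\le0.8^pM(s)+2^{-p}\xi\,\mathbf 1_{s>s_*}.
\]
By (\ref{y}), the function $Y=y+B$ is nondecreasing. By (\ref{size}) and
(\ref{rho}), $Y\gtrsim0.75^p\xi$ for $s\ge1/p$. Thus $B\le(M+Y)/10$ for all
$s$. Since $M\le\max(Y,B)$, we get $M\le Y$, and therefore
\[
\tfrac45Y\le y\le Y.
\]

For $t\ge T'$, concavity gives
$\sigma(X_1)\le\bar P_1+\sigma'(\bar X_1)\,\delta X_1$. Here
$\delta X_1\le-\xi/2+sY$, and
$s\,\sigma'(\bar X_1)\le2s\bar F(\frac14+s)\le2(I-z_1)$. Hence
\[
P_1-\sigma(X_1)\ge\tfrac12Y+\tfrac12\sigma'(\bar X_1)\,\xi\gtrsim0.75^p\xi,
\]
where we use the second term for $s\le1/p$ and the first for $s\ge1/p$. This
proves (\ref{G2}).

\medskip\noindent\emph{Step 4: the speed increases.}
Inequalities (\ref{G1}) and (\ref{G2}) are (\ref{D1}) and (\ref{D2}) for $X_1$,
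with margin $\xi$ and a factor $2$ to spare. Rescale with $c=1+\vartheta\xi$.
The function $X_1$ reaches $\ell x_*$ a time $O_p(\vartheta\xi)$ after $T'$, so
the rescaled state changes by $O_p(\vartheta\xi)$. From then on,
\[
\frac{P_1}{\ell c}-\sigma\Big(\frac{X_1}{\ell}\Big)\ge
\frac{\sigma(X_1)+2\beta\xi}{\ell c}-\sigma(X_1)
\ge2\beta\xi-O_p(\vartheta\xi).
\]
Both conditions persist if $\vartheta(p)$ is small.
\end{proof}

\subsection{Emergence of the wave}

From now on $p\ge p_0$ is fixed. For a front given by a solution of energy $H$,
let
\[
c_k=\sup\{c:\ X_k\text{ dominates the wave of speed }c\}.
\]
If this set is nonempty for one index, Proposition \ref{comp} shows that $c_k$
is nondecreasing from that index on. It is also bounded, because domination
implies $\ell c/2\le v_k\le\sqrt{2H}$ at the time of domination. The next
result says that a front that stops improving is the wave.

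\begin{proposition}
\label{rigid}Suppose that $k_n\to\infty$, or that $X_j\ge0$ satisfies
(\ref{X}) for all $j\in\mathbb Z$. Let $X_{k_n}$ dominate the wave of speed
$c_n'$ at the unscaled time $T_n$. If $c_n'$ and $c_{k_n+1}$ have the same
limit $c>0$, then for every $j\in\mathbb Z$,
\[
X_{k_n+j}(T_n+t)\to\ell\,\bar X(\tfrac14+ct-j)\quad\text{in }
C^1_{\rm loc}[0,\infty).
\]
\end{proposition}

\begin{proof}
Rescale by $c'_n$, and translate so that $k_n=0$ and $T_n=1/4$. Proposition
\ref{comp} gives $c_n'(1+\vartheta\xi_n)\le c_{k_n+1}$. Hence $\xi_n\to0$ and
$\mu_n\to0$.

At time $1/4$, each $X_j$ and $P_j$ is bounded in $n$. For $j\ge1$ this follows
from (\ref{D1}). For smaller $j$ it follows by descending induction from
\[
0\le X_{j-1}\le r_j+2X_j,\qquad P_{j-1}=P_j+v_{j-1},
\]
and the bound on the energy. The forces are also bounded. So a subsequence
converges to a solution of (\ref{X}) on $\mathbb Z\times[1/4,\infty)$, with
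$|v_j|$ and $(r_j)_+$ bounded.

Since $\mu_n\to0$, the limit has the same state as the wave for $j\ge1$ at time
$1/4$. Since $\zeta_n\to z_0>0$ and $\xi_n\to0$, the time that $P_1$ needs to
reach any level in $(z_0,z_1]$ tends to that of the wave. Therefore
$X_1=\bar X_1$ on $[1/4,5/4]$. By uniqueness, $X_j=\bar X_j$ there for $j\ge2$.

If $X_j$ and $X_{j+1}$ agree with the wave on this interval, then
$F(r_j)=F(\bar r_j)>0$. So $r_j=\bar r_j$, and $X_{j-1}$ agrees as well. By
induction, all $X_j$ agree with the wave on $[1/4,5/4]$. Gronwall's inequality
for $\sup_j|q_j-\bar q_j|$ extends the equality to later times. Thus every
subsequential limit is the wave.
\end{proof}

\begin{theorem}
\label{T1}Let $p\ge p_0$. Let $q$ be a solution of (\ref{Eq}) of finite energy,
on the whole line or on a half-line with a free left end. Suppose that
$q_j(0)=\dot q_j(0)=0$ for $j\ge0$, and that $q_0$ does not vanish for all
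$t>0$. Then there are $c>0$ and a piecewise linear function $x(t)$, with
$\dot x(t)\to c$, such that for every $L$,
\[
\lim_{t\to\infty}\sum_{j\ge x(t)-L}
\Big(|q_j(t)-\ell Q(x(t)-j)|+|\dot q_j(t)-\ell c\,Q'(x(t)-j)|\Big)=0.
\]
\end{theorem}

\begin{proof}
The convex function $X_0$ is not identically zero. Let $t_0$ be the last time
at which it vanishes. Then $\|Z(t_0)\|_1=0$ and $X_0(t_0+1)>0$. So Proposition
\ref{start} applies to $X^{c'}$ for all small $c'$, and $c_k$ increases to a
finite limit $c>0$.

Choose speeds $c_k'\to c$ dominated by $X_k$, and let $T_k$ be the
corresponding times. Proposition \ref{rigid} applies. Since
$X_{k+1}(T_{k+1})\to\ell x_*$, it shows that $T_{k+1}-T_k\to1/c$. Set
$x(T_k)=k+1/4$ and interpolate linearly.

As $q_j=X_j-X_{j+1}$, the terms of the sum at a bounded distance from $x(t)$
tend to zero. By (\ref{D1}) and Gronwall's inequality, $\|Z\|_{k+1}$ is bounded
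on $[T_k,T_{k+1}]$, uniformly in $k$. So the remaining terms have a summable
majorant.
\end{proof}

\subsection{Localized solutions}

\begin{theorem}
\label{T2}Let $p\ge p_0$. Let $q$ solve (\ref{Eq}) on
$\mathbb Z\times\mathbb R$, with
\[
|r_j(t)|+|v_j(t)|\le N\exp(-\kappa|j-x(t)|)
\]
for some constants $N,\kappa>0$ and some function $x$. Then either $q$ is an
equilibrium, or $q_j=\ell Q(c(t-t_0)-j)+\mathrm{const}$ for some $c>0$ and
$t_0$, up to the reflection $q_j\mapsto-q_{-j}$.
\end{theorem}

\begin{proof}
The sums $d=\sum r_j$ and $m=\sum v_j$ are conserved, and
\[
\frac d{dt}\sum jr_j=m,\qquad\frac d{dt}\sum jv_j=\sum F(r_j).
\]
Also $\sum jr_j=d\,x(t)+O(1)$ and $\sum jv_j=m\,x(t)+O(1)$.

If $m=0$, then $\sum F(r_j)$ is integrable and uniformly continuous, so it
tends to zero. Thus $\sup_j|\ddot r_j|\to0$. As $r$ is bounded, it follows that
$\sup_j|v_{j-1}-v_j|\to0$. By localization, the energy tends to zero. So $H=0$
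and $q$ is an equilibrium.

If $m\ne0$, then $d\ne0$ and $x(t)=mt/d+O(1)$. After a reflection we may take
$x(t)=t/\tau$ with $\tau>0$. The function $P_j=\sum_{i\ge j}v_i$ increases from
$0$ to $m$, and $X_j=\int_{-\infty}^tP_j$ solves (\ref{X}).

For $t\le j\tau$, both $X_j$ and $P_j$ decay exponentially in $j\tau-t$,
uniformly in $j$. Each use of $F(r_j)\le(X_{j-1}+X_{j+1})^p$ multiplies the
rate by $p$. Hence there is $N'$, independent of $k$, such that
\[
\|Z(t)\|_k\le N'\exp(t-k\tau)\ \text{ for }t\le k\tau,\qquad
X_k(k\tau+N')\ge1.
\]
Rescale with a small $c$, and start at the unscaled time $k\tau-3\log(1/c)$.
The rescaled norm $\|Z\|_k$ is then at most $N'c^2/\ell$. Moreover, $X_k^c$
passes $x_*$ within a rescaled time $c(3\log(1/c)+N')$. Both quantities tend to
zero with $c$. By Proposition \ref{start}, the $c_k$ have a positive lower
bound.

The monotone sequence $c_k$ therefore has positive limits $c_\pm$ as
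$k\to\pm\infty$. We apply Proposition \ref{rigid} at both ends. The differences
$T_n-k_n\tau$ are bounded, since $v_{k_n}(T_n)$ is bounded below. By
localization, $H$ equals the energy of the wave of speed $c_+$, and also that
of the wave of speed $c_-$. This energy is proportional to $\ell^2c^2$. So
$c_-=c_+$, and $c_k$ is constant. Proposition \ref{rigid} with $k_n=0$ now
shows that $q$ is the wave.
\end{proof}

\section{Applications}

\subsection{A single striker}

Hinch and Saint-Jean \cite{HS} studied numerically the impact of one bead on a
line of touching beads. On the half-line $j\ge0$, the data are $q(0)=0$,
$v_0(0)=V>0$ and $v_j(0)=0$ for $j\ge1$.

\begin{proposition}
For large $p$, this solution has a leading solitary wave that carries at least
a fraction $1-0.75^p$ of the energy. If $c$ is its speed, the energy in the
region $j\ge0.9^pct$ converges to the energy $H_c$ of the wave. Thus no other
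pulse survives in that region.
\end{proposition}

\begin{proof}
Theorem \ref{T1} applies after a shift of the index. By scaling, assume
$V=I+\beta$. Since $X_0=Vt$, Proposition \ref{light} shows that $X_0$ dominates
the wave of speed one with margin $1$. Hence $c\ge1$ and
$H_c\ge\frac12(\bar P(\frac12)-\bar P(-\frac12))^2$. By Proposition
\ref{wave}, $H-H_c\lesssim0.7^p$. This proves the first claim.

For the second we use a weighted energy, as in \cite{MM,Mi}. Let
$E_j=v_j^2/2+W(r_j)$, with $r_0=0$. Then
$\dot E_j=F(r_j)v_{j-1}-F(r_{j+1})v_j$. Fix a large $L$. For large $t$, the
sites $j\le x(t)-L$ hold energy $\lesssim0.7^p$. At these sites
\[
|F(r_j)v_{j-1}|\le0.85^p(E_j+E_{j-1}).
\]
Let $\psi(s)=1/(1+e^{-s})$, which satisfies $|\psi''|\le\psi'\le e^{-s}$. For
large $t_0$ and $L'>L$, set
\[
\mathcal H(t)=\sum_j\psi(j-y(t))E_j,\qquad y(t)=x(t_0)-L'+0.87^p(t-t_0).
\]
The motion of the weight dominates the flux at the sites $j\le x(t)-L$. So
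$\dot{\mathcal H}\le C_p\exp(y(t)-x(t)+L)$, and
$\mathcal H(t)\le\mathcal H(t_0)+C_pe^{L-L'}$ for $t\ge t_0$. By Theorem
\ref{T1}, $\limsup_{t_0\to\infty}\mathcal H(t_0)\le H_c$. Letting $t$, $t_0$
and $L'$ tend to infinity in this order gives the upper bound. The lower bound
follows from Theorem \ref{T1}.
\end{proof}

\subsection{Finite disturbances never disperse completely}

Let $p\ge p_0$, and suppose that the beads with $j\ge N$, and those with
$j\le-N$, are initially at rest and touching. If $H>0$, then at least one
solitary wave is emitted.

By Theorem \ref{T1} and its reflection, it suffices to show that one of the
beads $\pm N$ moves. Suppose that neither does. Since each $r_j$ is bounded
above, all $q_j$ are bounded. The impulses $P_j$ are monotone and bounded. So
the velocities converge, necessarily to zero. The forces are integrable and
uniformly continuous, so they also tend to zero. Hence $H=0$, a contradiction.

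\subsection{Beads separated by gaps}

With gaps the comparison principle is elementary, and it holds for every $p>1$,
including $p=3/2$. Replace the compression by $r_j=q_{j-1}-q_j-g$, with $g>0$.

Consider an isolated collision at speed $u$ with a bead at rest, starting at
time zero. Let $s_u$ be its duration and $B_u(s)$ the velocity of the target.
During the collision the target moves a distance
\[
d(u)=\int_0^u\frac{z\,dz}{[(p+1)z(u-z)]^{p/(p+1)}}=d(1)\,u^{2/(p+1)}.
\]
Define $u_*$ by $d(u_*)=g$. It is the largest speed for which the collision
ends before the next bead is compressed. For $u\le u_*$, successive binary
collisions form a compactly supported wave, with velocity profile
$B_u(s)-B_u(s-\tau_u)$ and delay $\tau_u=s_u+(g-d(u))/u$. Compactly supported
waves in chains with gaps were reported by James \cite{Ja}.

\begin{proposition}
Let $p>1$ and $H<u_*^2/2$. Suppose that $q_j(0)=v_j(0)=0$ for $j\ge0$, and that
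the bead $0$ is eventually set in motion. Let $t_j$ be the time at which the
gap $j$ first closes. Then there is $u>0$ such that $t_{j+1}-t_j\to\tau_u$ and
\[
v_j(t_j+s)\to B_u(s)-B_u(s-\tau_u)\quad\text{uniformly for }
0\le s\le\tau_u+s_u.
\]
\end{proposition}

\begin{proof}
Until time $t_{j+1}$ we have $v_j=P_j$. Let
$u_j=P_j(t_{j+1})\le\sqrt{2H}<u_*$. Then $u_0>0$. After $t_j$, use $z=P_j$ as
in (\ref{z}):
\[
W(r_j)=z(u_{j-1}-z)+A_j(z),\qquad
A_j(z)=\int_0^z(P_{j-1}-u_{j-1}+P_{j+1})\,dP_j.
\]
The integrand is nonnegative. So the bead $j$ reaches the speed $u_{j-1}$
within a distance $d(u_{j-1})<g$. Thus $u_j\ge u_{j-1}$, and $u_j$ converges to
some $u\in(0,u_*)$.

Suppose that $A_j(u_{j-1})\ge\eta>0$ for infinitely many $j$. Then
$W(r_j)\ge\eta/2$ for $u_{j-1}\le z\le u_{j-1}+\eta'$, with $\eta'>0$
independent of $j$. For small $\eta'$, this interval is crossed within a
distance less than $g-d(u)$. This gives $u_j\ge u_{j-1}+\eta'$ infinitely
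often, which is impossible. Hence $A_j(u_{j-1})\to0$.

Dominated convergence in $\int dz/F(r_j)$, together with $P_j\le u$ before
$t_{j+1}$, gives $P_j(t_j+s)\to B_u(s)$ up to the closing of the next gap. It
follows that $t_{j+1}-t_j\to\tau_u$. Finally, $A_{j+1}(u_j)\to0$ and the
monotonicity of $P_j$ give $P_j(t_{j+1}+s)\to u$ for $0\le s<s_u$. The claim
follows from $v_j=P_j-P_{j+1}$ and the uniform bound on the forces.
\end{proof}

\section*{Appendix}

We prove Proposition \ref{wave}. The decay in (i) is due to English and Pego
\cite{EP}. Limits such as (ii) are known for related potentials
\cite{He,He2,HM}; we give a short proof for the power law.

Since $\int K=1$ and $R$ is monotone, (\ref{R}) gives $R(t+1)\le R(t)^p$ for
$t\ge0$. Put $R_0=R(0)\ge1$ and $m=\int_0^1\bar F$. Then
$R_0=2\int_0^1(1-t)\bar F\in[m,2m]$. Differentiating (\ref{R}), we get
\[
R'(t)=\int_t^{t+1}\bar F-\int_{t-1}^t\bar F.
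\]
It follows that
\[
W(R(t))=\iint_{s<t<s',\ s'-s<1}\bar F(s)\bar F(s')\,ds\,ds',
\]
because both sides have derivative $\bar FR'$ and vanish at $-\infty$. At $t=0$
the right side lies in $[m^2/4,m^2]$. Therefore
\[
(p+1)/16\le R_0^{p-1}\le p+1.
\]
This proves (i), and shows that $R_0\to1$.

For large $p$ we have $|R'|\le2m\le3$. So
$\bar F\ge R_0^p(1-3/p)^p\ge\kappa p$ on $[0,1/p]$, with an absolute constant
$\kappa>0$. For $1/p\le t\le1$, evenness and monotonicity give
\[
-R'(t)\ge\int_0^t\bar F-\int_1^{1+t}\bar F\ge\kappa-2t.
\]
Hence $\limsup_{p\to\infty}R(t)<1$ for each $t>0$. By (i),
$\int_{|s|>t}(1+|s|)\bar F\,ds\to0$. Since $\int K\bar F=R_0\to1$, the measures
$\bar F\,ds$ converge to the unit mass at zero, together with their first
absolute moments. This gives (ii).

For $t\ge0$ we have $\bar F(t+1)\le\min(\bar F(t),1/2)$ and
$\bar F(t+1)\le\bar F(t)^p$. Thus
\[
\bar P(-t)=I-\bar P(t)\le\sum_{n\ge0}\bar F(t+n)\le3\bar F(t),
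\]
which is (iii).

Integrating (iii) gives $\bar X\le3\bar P$ for $t\le0$, and so
$\bar X\le4\bar P$ for $t\le1/4$. Also
$R(t-1)=\bar X(t)-2\bar X(t-1)+\bar X(t-2)\le\bar X(t)$. For $t\le1/4$ we
obtain
\[
(\bar X+\bar P+\bar F)(t-1)\le13\bar F(t-1)
\le13R(3/4)^{p-1}\bar X(t)\lesssim4^{-p}\bar P(t).
\]
Each further site gains another factor $e^{o(p)}4^{-p}\le2^{-p}$. This proves
(iv).

\end{document}
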